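\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[The De Giorgi--Nash exponent]{The H\"older exponent in the
De Giorgi--Nash theorem: sharp dependence on dimension and ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha$ be the best H\"older exponent for divergence form
elliptic or parabolic equations in $\bR^{d}$ with symmetric measurable
coefficients whose eigenvalues lie in $[K^{-1},K]$. With
$S=(K-K^{-1})/2$, we prove that
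$$
\Big|\ln(1/\alpha)-\big(S\arctan S-\tfrac12\ln(1+S^{2})\big)\,d\,\Big|
\leq5(1+S\sqrt d\,).
$$
This gives the exact exponential rate at which $\alpha$ decays with the
dimension. It also shows that in high dimensions $\alpha$ stays away
from zero if and only if $K-1=O(d^{-1/2})$.

In the plane, where the elliptic exponent equals $1/K$, we show that
the parabolic one is exponentially small in $K$.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the size of the H\"older exponent of weak solutions of
\begin{equation}\label{par}
\partial_{t}u=\dv\big(a(t,x)Du\big)
\end{equation}
and of
\begin{equation}\label{ell}
\dv\big(a(x)Du\big)=0
\end{equation}
in $d$ space variables. The matrix $a$ is symmetric and measurable, and
its eigenvalues lie in $[K^{-1},K]$. Let $\alpha_{P}(d,K)$ and
$\alpha_{E}(d,K)$ be the best exponents valid for all equations
\eqref{par} and \eqref{ell}, respectively. They are positive by the
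theorems of Nash \cite{Na} and De Giorgi \cite{DG}. We estimate them
from both sides with absolute constants. One consequence is that, for
either exponent and every $K>1$,
\begin{equation}\label{limit}
\lim_{d\to\infty}\alpha(d,K)^{1/d}=\sqrt{1+S^{2}}\,e^{-S\arctan S},
\qquad S=\tfrac12(K-K^{-1}).
\end{equation}
As far as we know, the exponential rate of these exponents has not been
identified before.

Earlier results are of three kinds.

(i) The Harnack inequalities of Bombieri and Giusti \cite{BG} and of
Moser \cite{Mo} give $\alpha_{E}\geq\alpha_{P}\geq e^{-N(d)K}$, with no
sharp information on $N(d)$. A recent extension of this theory, with
optimal growth of the Harnack constant in the ellipticity, is in
\cite{AAKT}.

(ii) Piccinini and Spagnolo \cite{PS} proved that $\alpha_{E}(2,K)=1/K$.
So an optimal Harnack constant need not yield an optimal H\"older
exponent.

(iii) For $d\geq3$ it was long unknown whether $\alpha_{E}$ behaves like
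a power of $K$ (see \cite{Ms}). Guerra \cite{Gu} recently showed that,
for fixed $d\geq3$, it is exponentially small in $K$.

Two questions remain after these works. The first is to find the rate
in the exponential, and in particular to decide when the exponent can
be taken independent of $d$. The second concerns parabolic equations in
the plane, for which (i) and (ii) leave the whole range between
$e^{-NK}$ and $1/K$. We answer the first with a relative error that
tends to zero as $d\to\infty$. We answer the second by showing that the
exponential behavior is the true one. We do not find the limit of
$K^{-1}\ln(1/\alpha)$ as $K\to\infty$ with $d$ fixed; see
Remark~\ref{rem fixed}.

The main tool is a monotonicity formula. We measure a positive solution
in $L_{p}$ with respect to a Gaussian cut-off, and let both $p$ and the
width of the cut-off move with time along an explicit curve. On this
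curve the terms produced by the equation cancel exactly against those
produced by the logarithmic Sobolev inequality. Differentiating a norm
with a moving exponent is the method of Gross \cite{Gr}; it is applied
to heat kernels in \cite{Da}. For exponents below one see Borell
\cite{Bo}, and for dimensional inequalities with moving heat kernel
measures see \cite{BBG}.

Our examples are first built for the Laplacian with a divergence-free
drift. They are then turned into symmetric equations by an algebraic
device familiar from the theory of quasiharmonic fields \cite{IS}. Such
drifts are used to destroy continuity in \cite{SVZ} and to carry a
localized subsolution in \cite{AD}. For fixed $d\geq3$ the qualitative
content of our stationary example is Guerra's theorem. What we need
from that example is its exact rate, which turns out to be the one
given by the monotonicity formula.

Section \ref{sec setting} fixes the notation and lists the classical
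facts we use. The results are stated in Section \ref{sec main}. The
monotonicity formula is derived in Section \ref{sec aux} and converted
into a H\"older estimate in Section \ref{sec lower}. The two examples
occupy Section \ref{sec upper}.

\section{Setting and notation}\label{sec setting}

Throughout, $K>1$ and
$$
S=\frac{K-K^{-1}}2,\qquad c=\frac{K+K^{-1}}2=\sqrt{1+S^{2}},
\qquad m=S\sqrt d,
$$
$$
\Phi=S\arctan S-\tfrac12\ln(1+S^{2})=\int_{0}^{S}\arctan s\,ds.
$$
The expression $d\,\Phi$ always means a product. We have
$(K-1)/2\leq S\leq K-1$ and
\begin{equation}\label{Phi}
\frac{S^{2}}{2(1+S^{2})}\leq\Phi\leq\tfrac12\min(S^{2},\pi S).
\end{equation}
Also, $\Phi$, $\min(S,S^{2})$, and $(K-1)^{2}/K$ are comparable with
absolute constants.

Let $\bS_{K}$ be the set of symmetric $d\times d$ matrices with
eigenvalues in $[K^{-1},K]$. Since $K^{\pm1}=c\pm S$, a symmetric $a$
is in $\bS_{K}$ if and only if $\|a-cI\|\leq S$ in the operator norm.
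We write $Du$ for the gradient in $x$, $B_{r}=\{|x|<r\}$, and
$\gamma_{x,v}$ for the Gaussian measure with mean $x$ and covariance
$vI$. The class $C^{\infty}_{b}$ consists of smooth functions that are
bounded along with all their derivatives. Weak solutions are taken from
the usual local energy class.

We use the following classical facts (see \cite{Ar}, \cite{LSU}). They
hold for bounded measurable uniformly elliptic $a$, symmetric or not.

(a) Weak solutions of \eqref{par} are continuous and obey the maximum
principle. They are smooth in any open set where $a$ is smooth.

(b) There is a fundamental solution $\Gamma(t,x;s,y)$. It is a
probability density in $y$ and admits two-sided Gaussian bounds. Set
$$
P_{s,t}f(x)=\int_{\bR^{d}}\Gamma(t,x;s,y)f(y)\,dy.
$$
For bounded continuous $f$ this is a weak solution for $t>s$,
continuous up to $t=s$. For $f\in C^{\infty}_{0}$ it is the unique
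finite energy solution of the Cauchy problem. If
$a,f\in C^{\infty}_{b}$, it is of class $C^{\infty}_{b}$ on bounded
time intervals.

We also use two Gaussian inequalities (see \cite{Gr}, \cite{BGL}). For
any smooth probability density $\rho>0$ with finite second moment and
any $w>0$,
\begin{equation}\label{lsi}
\int\rho\ln\rho\,dx\leq\frac w2\int|D\ln\rho|^{2}\rho\,dx
-d-\frac d2\ln(2\pi w).
\end{equation}
For any $1$-Lipschitz $h$ with $\int h\,d\gamma_{x,w}=0$ and any real
$\lambda$,
\begin{equation}\label{herbst}
\int e^{\lambda h}\,d\gamma_{x,w}\leq e^{\lambda^{2}w/2}.
\end{equation}

\begin{definition}
The number $\alpha_{P}(d,K)$ is the supremum of those $\alpha\in(0,1]$
for which every weak solution of \eqref{par}, in any cylinder and with
any measurable $\bS_{K}$-valued $a$, is locally H\"older continuous
with exponent $\alpha$ in $x$ and $\alpha/2$ in $t$. The number
$\alpha_{E}(d,K)$ is defined in the same way from \eqref{ell}.
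\end{definition}

Solutions of \eqref{ell} also solve \eqref{par}, so
$\alpha_{P}\leq\alpha_{E}$. Ellipticity will enter the quantitative
arguments only through the next lemma.

\begin{lemma}\label{lem alg}
(i) Let $\|a-cI\|\leq S$ and $b=ca$. Then for all $G,\xi\in\bR^{d}$
\begin{equation}\label{alg}
bG\cdot G+bG\cdot\xi\geq\tfrac12|G|^{2}+G\cdot\xi-\tfrac12S^{2}|\xi|^{2}.
\end{equation}

(ii) Let $g,j\in\bR^{d}$ satisfy $(j-g)\cdot g=0$ and $|j-g|\leq S|g|$.
Then there is $a=a(g,j)\in\bS_{K}$ with $ag=j/c$. It can be chosen to
be a Borel function of $(g,j)$, positively homogeneous of degree zero.
\end{lemma}

\begin{proof}
(i) Since $c^{2}-S^{2}=1$, the inequality $|aG-cG|^{2}\leq S^{2}|G|^{2}$
says that $|aG|^{2}-2c\,aG\cdot G+|G|^{2}\leq0$. Multiplied by $c^{2}$,
this becomes
$$
|bG-G|^{2}\leq S^{2}(2bG\cdot G-|G|^{2}).
$$
Now \eqref{alg} follows from
$(bG-G)\cdot\xi\geq-\tfrac12S^{-2}|bG-G|^{2}-\tfrac12S^{2}|\xi|^{2}$.

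(ii) We have $j\cdot g=|g|^{2}$ and $|j|\leq c|g|$. Hence $h=j/c-cg$
satisfies
$$
|h|^{2}=c^{-2}|j|^{2}-2|g|^{2}+c^{2}|g|^{2}\leq S^{2}|g|^{2}.
$$
If $h=0$, take $a=cI$. Otherwise $g\ne0$, and we take
$a=cI+(|h|/|g|)U$. Here $U$ is the reflection in a hyperplane that
interchanges $g/|g|$ and $h/|h|$, or $U=I$ if these vectors coincide.
\end{proof}

\section{Main results}\label{sec main}

\begin{theorem}\label{thm main}
Let $d\geq1$, $K>1$, and let $\alpha$ be either $\alpha_{E}(d,K)$ or
$\alpha_{P}(d,K)$. Then
\begin{equation}\label{main}
|\ln(1/\alpha)-d\,\Phi|\leq5(1+S\sqrt d\,).
\end{equation}
\end{theorem}

The two halves of \eqref{main} come from the next two theorems.

\begin{theorem}\label{thm lower}
Set
$$
\alpha_{0}=\tfrac1{100}\exp(-d\,\Phi-3S\sqrt d\,).
$$
For any measurable $\bS_{K}$-valued $a$ on $\bR^{d+1}$, bounded Borel
$f$, $t>s$, and $x,y\in\bR^{d}$,
\begin{equation}\label{holder}
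|P_{s,t}f(x)-P_{s,t}f(y)|\leq
3\Big(\frac{|x-y|}{\sqrt{t-s}}\Big)^{\alpha_{0}}\sup|f|.
\end{equation}
Moreover, $\alpha_{P}(d,K)\geq\alpha_{0}$.
\end{theorem}

\begin{theorem}\label{thm ell}
Let $d\geq3$ and $M:=(d-2)\Phi\geq1$. Then, for some measurable
$\bS_{K}$-valued $a(x)$, equation \eqref{ell} has a nonzero weak
solution in $\bR^{d}$ that is positively homogeneous of a degree
$\beta$ with
$$
0<\beta\leq15\sqrt M\,e^{-M}.
$$
In particular, $\alpha_{E}(d,K)\leq15\sqrt M\,e^{-M}$.
\end{theorem}

Let us derive Theorem \ref{thm main} from them. Theorem \ref{thm lower}
gives $\ln(1/\alpha)\leq d\,\Phi+3m+5$. In the other direction, if
$(d-2)\Phi<1$, then $d\,\Phi\leq1+\pi m$ by \eqref{Phi}, while
$\ln(1/\alpha)\geq0$. Otherwise Theorem \ref{thm ell} applies. Since
$M\leq m^{2}$, it gives
$$
d\,\Phi-\ln(1/\alpha)\leq2\Phi+\ln15+\tfrac12\ln M\leq\pi m+3+m.
$$

For $d=2$ inequality \eqref{main} gives no upper bound on $\alpha$, and
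by \cite{PS} no stationary example can have an exponent below $1/K$.
Dependence on time changes this.

\begin{theorem}\label{thm plane}
If $S\geq10$, then $\alpha_{P}(2,K)\leq S^{2}e^{-S/2}$.
\end{theorem}

\begin{corollary}
Let $\alpha$ be either $\alpha_{E}$ or $\alpha_{P}$.

(i) If $d\to\infty$ and $(K-1)\sqrt d\to\infty$, then
$\ln(1/\alpha)/(d\,\Phi)\to1$. In particular, \eqref{limit} holds.

(ii) There is an absolute constant $N$ such that, for all $d\geq2$ and
$K>1$,
$$
N^{-1}\exp\Big(-Nd\,\frac{(K-1)^{2}}K\Big)\leq\alpha_{P}(d,K)
\leq N\exp\Big(-\frac dN\,\frac{(K-1)^{2}}K\Big).
$$
The same holds for $\alpha_{E}$ if $d\geq3$.

(iii) On a set of pairs $(d,K)$ with $d\geq2$, the exponent $\alpha$ is
bounded away from zero if and only if $(K-1)\sqrt d$ is bounded.
\end{corollary}

Indeed, $d\,\Phi$ is comparable to $\min(m^{2},m\sqrt d\,)$, so (i)
follows from \eqref{main}. The same fact gives $m\leq N(1+d\,\Phi)$,
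and hence the lower bound in (ii). The upper bound follows from Theorem
\ref{thm ell}, where $M\geq d\,\Phi/3$, and from Theorem
\ref{thm plane}. Where these theorems do not apply, $d\,\Phi$ is
bounded and $\alpha\leq1$ suffices. Assertion (iii) follows from (ii)
and from $\alpha_{E}(2,K)=1/K$.

\begin{remark}\label{rem fixed}
Let $d$ be fixed and $K\to\infty$. For $d\geq3$ all limit points of
$K^{-1}\ln(1/\alpha)$ lie between $\pi(d-2)/4$ and
$\pi d/4+3\sqrt d/2$. For $\alpha_{P}(2,K)$ they lie between $1/4$ and
$\pi/2+3/\sqrt2$. We do not know the exact values.
\end{remark}

\begin{remark}
The proof of Theorem \ref{thm lower} uses $\|a-cI\|\leq S$ but not
symmetry. It therefore covers $a=(I+\Sigma)/c$ with $\Sigma$
skew-symmetric and $\|\Sigma\|\leq S$. Both of our examples solve
equations of this form. So Theorems \ref{thm main} and \ref{thm plane}
also hold for the Laplacian with a divergence-free drift whose stream
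matrix has norm at most $S$.
\end{remark}

\section{An auxiliary inequality}\label{sec aux}

In this section $a\in C^{\infty}_{b}$ is $\bS_{K}$-valued, $b=ca$, and
$P_{s,t}$ refers to the equation
\begin{equation}\label{beq}
\partial_{t}u=\dv(bDu).
\end{equation}
For $q\in\bR$ put
$$
\theta(q)=\frac1{1+S^{2}q^{2}},\qquad
\Theta(q)=\int_{-1}^{q}(1+r)\theta^{2}(r)\,dr,
$$
$$
\Psi(q)=\int_{-1}^{q}\frac{\ln(1+S^{2}r^{2})}{2r^{2}}\,dr.
$$
Note that $\Theta(q)>0$ for all $q\ne-1$. Furthermore,
\begin{equation}\label{Psi}
\Psi(0)=\Phi,\qquad0\leq\Psi'\leq S^{2}/2,
\end{equation}
where the equality is obtained by integrating by parts.

\begin{lemma}\label{lem mono}
Let $T>0$ and $q_{0}\notin\{-1,0\}$. Set
$$
p_{0}=\frac{q_{0}}{1+q_{0}},\qquad
v_{0}=T\,\frac{(1+q_{0})^{2}\theta(q_{0})}{\Theta(q_{0})}.
$$
Let $f\in C^{\infty}_{b}$ and $\inf f>0$. If $q_{0}>-1$, then for all
$s$ and $x$
\begin{equation}\label{hyper}
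P_{s,s+T}f(x)\geq e^{-d\,\Psi(q_{0})}
\Big(\int f^{p_{0}}\,d\gamma_{x,v_{0}}\Big)^{1/p_{0}}.
\end{equation}
If $q_{0}<-1$, the opposite inequality holds.
\end{lemma}

\begin{proof}
By translation it suffices to estimate $u(T,0)$, where $u(t)=P_{0,t}f$.
The function $\ln u$ is of class $C^{\infty}_{b}$ on
$[0,T]\times\bR^{d}$, which justifies the differentiations and
integrations by parts below.

\emph{Step 1. Partial derivatives.}
Let $\gamma_{v}$ be the density of $\gamma_{0,v}$. For
$q\notin\{-1,0\}$ and $p=q/(1+q)$ define
$$
Z=\int u^{p}(t,x)\gamma_{v}(x)\,dx,\qquad F(t,v,q)=\frac1p\ln Z,
\qquad\rho=\frac{u^{p}\gamma_{v}}Z.
$$
Write $\langle\cdot\rangle$ for integration against $\rho\,dx$, and let
$$
G=(1-p)D\ln u=\frac{D\ln u}{1+q},\qquad\xi=\frac xv,
$$
$$
X=\langle|G|^{2}\rangle,\qquad Y=\langle G\cdot\xi\rangle,\qquad
H=\langle\ln(\rho/\gamma_{v})\rangle.
$$
We have $D\gamma_{v}=-\xi\gamma_{v}$ and
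$\partial_{v}\gamma_{v}=\frac12\Delta\gamma_{v}$. Integrating by parts,
we find
\begin{equation}\label{partials}
\partial_{t}F=(1+q)\langle bG\cdot G+bG\cdot\xi\rangle,\qquad
\partial_{v}F=\frac{1+q}2\,Y.
\end{equation}
The derivative of $F$ in $p$ is $H/p^{2}$, and therefore
$\partial_{q}F=H/q^{2}$.

\emph{Step 2. Two estimates.}
Observe that $D\ln\rho=qG-\xi$ and $\int\xi\cdot D\rho\,dx=-d/v$. Hence
\begin{equation}\label{ident}
\langle|\xi|^{2}\rangle=\frac dv+qY,\qquad
\langle|D\ln\rho|^{2}\rangle=q^{2}X-qY+\frac dv.
\end{equation}
Put
$$
E=\frac12\Big(X+S^{2}qY-\frac{S^{2}d}v\Big).
$$
By \eqref{alg}, \eqref{partials}, and \eqref{ident},
\begin{equation}\label{first}
\frac{\partial_{t}F}{1+q}\geq\frac X2+Y-\frac{S^{2}}2\Big(\frac dv+qY\Big)
=E+(1-S^{2}q)Y.
\end{equation}

Next,
$$
H=\langle\ln\rho\rangle+\frac d2\ln(2\pi v)
+\frac v2\langle|\xi|^{2}\rangle.
$$
Apply \eqref{lsi} with $w=\theta v$, where $\theta=\theta(q)$, and use
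\eqref{ident}. This gives
$$
H\leq\frac{\theta v}2q^{2}X+\frac{1-\theta}2\,qvY
+\frac d2(\theta-1-\ln\theta).
$$
Since $1-\theta=\theta S^{2}q^{2}$ and $-\ln\theta=2q^{2}\Psi'(q)$, the
last inequality is the same as
\begin{equation}\label{second}
\partial_{q}F\leq\theta vE+d\,\Psi'(q).
\end{equation}

\emph{Step 3. The curve.}
Let $\tau=T/\Theta(q_{0})$. For $q$ between $-1$ and $q_{0}$ set
$$
t(q)=T-\tau\Theta(q),\qquad v(q)=\tau(1+q)^{2}\theta(q).
$$
Then $t(q)\in[0,T]$, and the curve joins $(t,v)=(T,0)$ at $q=-1$ to
$(0,v_{0})$ at $q=q_{0}$. Direct differentiation shows that
$$
(1+q)t'=-\theta v,\qquad\frac{1+q}2\,v'=\theta v(1-S^{2}q).
$$
Let $\bar F(q)=F(t(q),v(q),q)$. By \eqref{partials}, \eqref{first}, and
\eqref{second},
$$
\bar F'(q)=-\theta v\,\frac{\partial_{t}F}{1+q}
+\theta v(1-S^{2}q)Y+\partial_{q}F\leq d\,\Psi'(q).
$$
Since $\ln u$ is bounded, $\bar F$ extends continuously to $q=0$ when
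this point is on the curve. Thus $\bar F-d\,\Psi$ is nonincreasing
between $-1$ and $q_{0}$.

\emph{Step 4. The endpoint.}
Let
$$
\Lambda(q)=\int\ln u(t(q),x)\,\gamma_{v(q)}(x)\,dx.
$$
As $q\to-1$, we have $\Lambda(q)\to\ln u(T,0)$ and $\Psi(q)\to0$. If
$-1<q<0$, then $p<0$, and $\bar F(q)\leq\Lambda(q)$ by Jensen's
inequality. So for $q_{0}>-1$ monotonicity gives
$$
\bar F(q_{0})-d\,\Psi(q_{0})\leq\ln u(T,0),
$$
which is \eqref{hyper}. If $q<-1$, then $p>1$ and
$\bar F(q)\geq\Lambda(q)$. This gives the opposite inequality for
$q_{0}<-1$.
\end{proof}

\section{Proof of Theorem \protect\ref{thm lower}}\label{sec lower}

We first compare the fundamental solutions issuing from two nearby
points. Set
$$
\eta=\tfrac1{16}\exp(-d\,\Phi-2m),\qquad L=(1+3m)^{2}.
$$

\begin{lemma}\label{lem couple}
In the setting of Section \ref{sec aux}, let $|x-y|=\varepsilon>0$. Let
$\mu$ and $\nu$ be the probability measures with densities
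$\Gamma(t,x;t-\varepsilon^{2},\cdot)$ and
$\Gamma(t,y;t-\varepsilon^{2},\cdot)$. Then, for $\alpha\in(0,1)$ and
any bounded $g$ with finite H\"older seminorm $[g]_{\alpha}$,
\begin{equation}\label{couple}
\Big|\int g\,d\mu-\int g\,d\nu\Big|\leq
(1-\eta)^{1-\alpha}(L\varepsilon)^{\alpha}[g]_{\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem mono} twice, both times with $T=\varepsilon^{2}$.

First take $q_{0}=1/(1+m)$. Then $1/p_{0}=2+m$ and, by \eqref{Psi},
$$
d\,\Psi(q_{0})\leq d\,\Phi+m^{2}q_{0}/2\leq d\,\Phi+m/2.
$$
Also $\theta(q_{0})\geq1/2$ and $\Theta(q_{0})\leq(1+q_{0})^{2}/2$, so
that $v_{0}\geq\varepsilon^{2}$. By bounded almost everywhere
approximation, \eqref{hyper} extends to indicators of Borel sets.

For any Borel set $A$,
$$
|\gamma_{x,v_{0}}(A)-\gamma_{y,v_{0}}(A)|\leq
\varepsilon/\sqrt{2\pi v_{0}}<1/2.
$$
Hence one of the numbers $\gamma_{x,v_{0}}(A)$ and
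$\gamma_{y,v_{0}}(A^{c})$ is at least $1/4$. By \eqref{hyper},
$$
\mu(A)+\nu(A^{c})\geq e^{-d\,\Phi-m/2}\,4^{-2-m}\geq\eta.
$$
It follows that the measures $(\mu-\nu)^{+}$ and $(\mu-\nu)^{-}$, which
have the same mass, have mass at most $1-\eta$.

Now take $q_{0}=-2$ and call the corresponding variance $w$. Here
$p_{0}=2$ and $-d\,\Psi(-2)\leq m^{2}/2$. Since
$\Theta(-2)\geq\theta^{2}(-2)/2$, we have
$w\leq2(1+4S^{2})\varepsilon^{2}$. Let $h\in C^{\infty}_{b}$ be
$1$-Lipschitz with $\int h\,d\gamma_{x,w}=0$. By Jensen's inequality,
Lemma \ref{lem mono}, and \eqref{herbst}, for $\lambda>0$
$$
\lambda\int h\,d\mu\leq\ln\int e^{\lambda h}\,d\mu
\leq\frac{m^{2}}2+\frac12\ln\int e^{2\lambda h}\,d\gamma_{x,w}
\leq\frac{m^{2}}2+\lambda^{2}w.
$$
Optimizing in $\lambda$, we get
$\int h\,d\mu\leq m\sqrt{2w}\leq2m(1+2m)\varepsilon$.

The same argument applies to $-h$, and to $\nu$ and $\gamma_{y,w}$.
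The integrals of a $1$-Lipschitz function against $\gamma_{x,w}$ and
$\gamma_{y,w}$ differ by at most $\varepsilon$. After approximation we
conclude that, for every $1$-Lipschitz $h$,
$$
\int h\,d(\mu-\nu)\leq(1+4m+8m^{2})\varepsilon\leq L\varepsilon.
$$

By the Kantorovich--Rubinstein theorem \cite{Vi}, there is a measure
$\pi$ on $\bR^{d}\times\bR^{d}$ with marginals $(\mu-\nu)^{+}$ and
$(\mu-\nu)^{-}$ such that $\int|z-z'|\,d\pi\leq L\varepsilon$. Its mass
is at most $1-\eta$. The left side of \eqref{couple} does not exceed
$[g]_{\alpha}\int|z-z'|^{\alpha}\,d\pi$, and H\"older's inequality
yields \eqref{couple}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm lower}]
Write $\alpha=\alpha_{0}=0.16\,\eta e^{-m}$.

\emph{Step 1. Smooth coefficients.}
Let $u$ solve \eqref{beq} with $b$ as in Section \ref{sec aux} and
$u(0)=f\in C^{\infty}_{0}$. For any $t_{1}<\infty$ the quantity
$$
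A=\sup_{0<t\leq t_{1}}t^{\alpha/2}[u(t)]_{\alpha}
$$
is finite. Let $0<t\leq t_{1}$ and $\varepsilon=|x-y|>0$. If
$\varepsilon^{2}\leq t/2$, then Lemma \ref{lem couple} with
$g=u(t-\varepsilon^{2})$ gives
$$
|u(t,x)-u(t,y)|\leq\kappa A\,(\varepsilon/\sqrt t\,)^{\alpha},\qquad
\kappa:=(1-\eta)^{1-\alpha}(\sqrt2\,L)^{\alpha}.
$$
If $\varepsilon^{2}>t/2$, the same difference is at most
$2(\sqrt2\,\varepsilon/\sqrt t\,)^{\alpha}\sup|f|$. Therefore
$$
A\leq\max(\kappa A,\,2^{1+\alpha/2}\sup|f|).
$$
Here $\kappa<1$, because
$$
\ln\kappa\leq-\eta+\alpha\big(\eta+\tfrac12\ln2+6m\big)
\leq-\eta+6\alpha e^{m}<0.
$$
Thus $A\leq2^{1+\alpha/2}\sup|f|$.

If $u$ solves \eqref{par}, then $u(ct,x)$ solves an equation of the
form \eqref{beq}. So for smooth $a$ and $f\in C^{\infty}_{0}$ we have
\eqref{holder} with the constant $2(2c)^{\alpha/2}$. This constant is
less than $3$, since $c\leq e^{m}$ and $\alpha\leq e^{-3m}/100$.

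\emph{Step 2. Measurable coefficients.}
Let $a_{k}$ be mollifications of $a$ converging to $a$ almost
everywhere. They are $\bS_{K}$-valued because $\bS_{K}$ is convex. Let
$u_{k}$ and $u$ be the corresponding solutions with initial value
$f\in C^{\infty}_{0}$. The energy inequality bounds
$\|u_{k}(t)-u(t)\|_{L_{2}}$ by a constant times the space-time
$L_{2}$-norm of $(a_{k}-a)Du$, which tends to zero. Hence
\eqref{holder} holds for $f\in C^{\infty}_{0}$. It extends to bounded
Borel $f$ by dominated convergence.

\emph{Step 3. Local solutions.}
In this step the constants $N$ may depend on $d$, $K$, and the exponent
$\alpha'$ below. Extend $a$ by $I$ outside its domain. By scaling, it
suffices to consider a weak solution $u$ with $|u|\leq1$ in a
neighborhood of $[0,1]\times\bar B_{3}$.

Take continuous $\zeta$ and $\zeta_{1}$ with values in $[0,1]$ such
that $\zeta=1$ in $B_{2}$, $\zeta=0$ outside $B_{3}$, $\zeta_{1}=0$ in
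$B_{3/2}$, and $\zeta_{1}=1$ outside $B_{7/4}$. Let $0\leq s<t\leq1$.
By the Gaussian bounds, $P_{s,t}\zeta_{1}\geq1/N$ on $\partial B_{2}$
and $P_{s,t}\zeta_{1}\leq Ne^{-1/(N(t-s))}$ in $B_{1}$. The maximum
principle in $(s,1]\times B_{2}$, with a multiple of $P_{s,t}\zeta_{1}$
as a barrier, gives
\begin{equation}\label{local}
|u(t,x)-P_{s,t}(\zeta u(s))(x)|\leq N_{1}e^{-1/(N_{1}(t-s))},
\qquad x\in B_{1}.
\end{equation}

Let $t\in[1/2,1]$ and $x,y\in B_{1}$, with $\varepsilon=|x-y|$ small.
Choose $s$ so that $t-s=1/(N_{1}\ln(1/\varepsilon))$. By \eqref{holder}
and \eqref{local}, for any $\alpha'\in(0,\alpha)$,
$$
|u(t,x)-u(t,y)|\leq2N_{1}\varepsilon
+3\varepsilon^{\alpha}(N_{1}\ln(1/\varepsilon))^{\alpha/2}
\leq N\varepsilon^{\alpha'}.
$$
Consequently, for $s\geq1/2$, $x\in B_{1/2}$, and all $y\in\bR^{d}$,
$$
|\zeta(y)u(s,y)-u(s,x)|\leq N|x-y|^{\alpha'}.
$$
Integrate this against $\Gamma(t,x;s,y)\,dy$ and use \eqref{local}
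again. The result is $|u(t,x)-u(s,x)|\leq N(t-s)^{\alpha'/2}$. Since
$\alpha'<\alpha_{0}$ is arbitrary, $\alpha_{P}\geq\alpha_{0}$.
\end{proof}

\section{Proof of Theorems \protect\ref{thm ell} and
\protect\ref{thm plane}}\label{sec upper}

Both solutions below are odd in $x_{1}$. In both cases a
divergence-free drift shields a region where the solution is positive
from the hyperplane $x_{1}=0$.

\begin{proof}[Proof of Theorem \ref{thm ell}]
\emph{Step 1. Separation of variables.}
Let $n=d-2$. Write $x=(x_{1},x')$, $r=|x'|$, $e_{r}=(0,x'/r)$, and
$$
x_{1}=|x|\sin\varphi,\qquad r=|x|\cos\varphi.
$$
For a function $u=u(x_{1},r)$ that is odd in $x_{1}$, put
\begin{equation}\label{flux}
j=Du+S\sign(x_{1})\,(u_{x_{1}}e_{r}-u_{r}e_{1}).
\end{equation}
Then $(j-Du)\cdot Du=0$ and $|j-Du|=S|Du|$. Where $x_{1}\ne0$ and
$r\ne0$,
$$
\dv j=\Delta u+\sign(x_{1})\frac{nS}r\,u_{x_{1}}.
$$
Let $u=|x|^{\beta}f(\varphi)$ for $x_{1}>0$. The equation $\dv j=0$
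then becomes
$$
f''+n(S-\tan\varphi)f'+\beta(\beta+n+nS\tan\varphi)f=0,
\qquad0<\varphi<\pi/2,
$$
that is,
\begin{equation}\label{ode}
(Wf')'+\beta(\beta+V)Wf=0,
\end{equation}
where
$$
W=e^{nS\varphi}\cos^{n}\varphi,\qquad V=n(1+S\tan\varphi).
$$
The weight $W$ attains its maximum at $\varphi_{1}=\arctan S$, and
$W(\varphi_{1})=e^{n\Phi}=e^{M}$. This is how $\Phi$ enters the example.

\emph{Step 2. A family of solutions.}
For $\beta\geq0$ consider the Volterra equation
\begin{equation}\label{volterra}
f(\varphi)=1-\beta\int_{\varphi}^{\pi/2}\frac1{W(s)}
\int_{s}^{\pi/2}(\beta+V)Wf\,d\sigma\,ds.
\end{equation}
For $\sigma\in[s,\pi/2]$ we have
$(\beta+V)W(\sigma)\leq N\cos^{n-1}s$. Also
$\pi/2-s\leq(\pi/2)\cos s$. Therefore
$$
\int_{s}^{\pi/2}(\beta+V)W\,d\sigma\leq NW(s),
$$
with $N$ independent of $s$ and locally bounded in $\beta$.

So the $k$th term of the Neumann series for \eqref{volterra} is bounded
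by $(N\beta\pi/2)^{k}/k!$. The sum $f_{\beta}$ is Lipschitz on
$[0,\pi/2]$, is smooth on $[0,\pi/2)$, and satisfies \eqref{ode}. It
depends continuously on $\beta$ in the uniform norm. Moreover,
$f_{0}=1$, and $f_{\beta}$ is nondecreasing whenever it is nonnegative.

\emph{Step 3. The choice of $\beta$.}
Suppose that $f_{\beta}>0$ on $[0,\pi/2]$. By \eqref{volterra} and
monotonicity,
\begin{equation}\label{hardy}
f_{\beta}(\varphi_{1})\geq f_{\beta}(\varphi_{1})-f_{\beta}(0)
\geq\beta f_{\beta}(\varphi_{1})\int_{0}^{\varphi_{1}}\frac{ds}{W}
\int_{\varphi_{1}}^{\pi/2}VW\,d\sigma.
\end{equation}
Since $W(s)\leq e^{nSs}$ and $nS\varphi_{1}\geq M\geq1$, the first
integral is at least $(1-e^{-1})/(nS)$.

In the second integral substitute $z=\tan\sigma$, and keep only the
range $S\leq z\leq S+c/\sqrt n$. In this range
$$
(\ln W)_{z}=\frac{n(S-z)}{1+z^{2}}\geq-\frac{n(z-S)}{c^{2}},
$$
so that $W\geq e^{M-1/2}$. There we also have $1+Sz\geq c^{2}$ and
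$1+z^{2}\leq4c^{2}$. Hence
$$
\int_{\varphi_{1}}^{\pi/2}VW\,d\sigma
=n\int_{S}^{\infty}\frac{1+Sz}{1+z^{2}}\,W\,dz
\geq\frac{c\sqrt n}4\,e^{M-1/2}.
$$
By \eqref{Phi}, $S\sqrt n/c\leq\sqrt{2M}$. Thus \eqref{hardy} implies
$$
\beta\leq\frac{4\sqrt e}{1-e^{-1}}\,\frac{S\sqrt n}c\,e^{-M}
\leq15\sqrt M\,e^{-M}.
$$

Consequently there is a smallest $\beta$ with $\min f_{\beta}\leq0$,
and it lies in $(0,15\sqrt M\,e^{-M}]$. Fix this $\beta$. By continuity
$\min f_{\beta}=0$. Then $f_{\beta}$ is nondecreasing, and so
$f_{\beta}(0)=0$.

\emph{Step 4. The equation in $\bR^{d}$.}
Let $u=|x|^{\beta}f_{\beta}(\varphi)$ for $x_{1}\geq0$, extended as an
odd function of $x_{1}$. It is locally Lipschitz away from the origin,
and $|Du|+|j|\leq N|x|^{\beta-1}$. In particular,
$u\in W^{1}_{2,\rm loc}$.

We know that $\dv j=0$ where $x_{1}\ne0$ and $r\ne0$. On
$\{x_{1}=0,r>0\}$ we have $u_{r}=0$, so $j\cdot e_{1}$ is continuous
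across this set and the equation holds there weakly. Near points of the
axis $r=0$ other than the origin, $j$ is bounded. Cutting off an
$\varepsilon$-neighborhood of the axis in the weak formulation
therefore produces an error $O(\varepsilon^{d-2})$. Cutting off
$B_{\varepsilon}$ produces an error $O(\varepsilon^{\beta+d-2})$. Since
$d\geq3$, both errors vanish in the limit, and $\dv j=0$ in $\bR^{d}$.

Finally, take $a(x)=a(Du(x),j(x))$ from Lemma \ref{lem alg} (ii). Then
$aDu=j/c$, and $u$ solves \eqref{ell}.
\end{proof}

For $d=2$ we have $n=0$, and the drift $nS/r$ disappears. In its place
we use a time-dependent drift that carries a shrinking disc toward the
origin.

\begin{proof}[Proof of Theorem \ref{thm plane}]
\emph{Step 1. A radial profile.}
Let $\ell=S/2\geq5$ and $\delta=2\ell^{2}e^{-\ell}$. Then
$\delta<1/2$. Define the entire function
$\chi(s)=\sum_{k\geq0}\chi_{k}s^{k}$ by
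$$
\chi_{0}=1,\qquad(k+1)^{2}\chi_{k+1}=(k-\delta)\chi_{k}.
$$
It satisfies
\begin{equation}\label{kummer}
s\chi''+(1-s)\chi'+\delta\chi=0.
\end{equation}
Since $i-\delta\geq i^{2}/(i+1)$ for $i\geq1$, we have for $k\geq1$
$$
-\chi_{k}=\frac{\delta}{(k!)^{2}}\prod_{i=1}^{k-1}(i-\delta)
\geq\frac{\delta}{k^{2}\,k!}\geq\frac{\delta}{(k+2)!}.
$$
Hence $\chi$ is decreasing on $[0,\infty)$ and
$$
\chi(\ell)\leq1-\delta\ell^{-2}(e^{\ell}-1-\ell-\ell^{2}/2)
<1-\tfrac12\delta\ell^{-2}e^{\ell}=0.
$$

\emph{Step 2. The equation and a moving barrier.}
Let $R=\sqrt{2S}$. Define
$$
\psi(t,x)=\sign(x_{1})\frac{Rx_{2}}{2\sqrt{-t}}
\qquad\text{if }t<0\text{ and }|x_{2}|\leq R\sqrt{-t},
$$
and $\psi=0$ otherwise. Then $|\psi|\leq R^{2}/2=S$. Consider the
uniformly parabolic equation
\begin{equation}\label{skew}
\partial_{t}u=\dv j,\qquad j=Du+\psi\,(-u_{x_{2}},u_{x_{1}}).
\end{equation}

Put $z=x/\sqrt{-t}-Re_{1}$ and $Q=\{(t,x):-1<t<0,\ |z|<R\}$. In $Q$ we
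have $x_{1}>0$ and $|x_{2}|<R\sqrt{-t}$, so there \eqref{skew} reads
\begin{equation}\label{inQ}
\partial_{t}u=\Delta u+\frac R{2\sqrt{-t}}\,u_{x_{1}}.
\end{equation}
Let $w=(-t)^{\delta}\chi(s)$ with $s=|z|^{2}/4$. Then
$$
\partial_{t}w=(-t)^{\delta-1}\big(-\delta\chi+(s+Rz_{1}/4)\chi'\big),
$$
$$
\Delta w=(-t)^{\delta-1}(s\chi''+\chi'),\qquad
\frac R{2\sqrt{-t}}\,w_{x_{1}}=(-t)^{\delta-1}\frac{Rz_{1}}4\chi'.
$$
By \eqref{kummer}, $w$ satisfies \eqref{inQ}. On the lateral boundary
of $Q$ we have $s=\ell$, and therefore $w<0$.

\emph{Step 3. Comparison.}
The set $\{w(-1,\cdot)\geq0\}$ is a compact subset of $\{x_{1}>0\}$,
and $w\leq1$. Choose $f\in C^{\infty}_{0}(\bR^{2})$ that is odd in
$x_{1}$, nonnegative for $x_{1}>0$, and equal to $1$ on this set. Let
$u$ solve \eqref{skew} for $t>-1$ with $u(-1,\cdot)=f$.

Because $\psi$ is odd in $x_{1}$, equation \eqref{skew} is invariant
under $x_{1}\to-x_{1}$. By uniqueness, $u$ is odd in $x_{1}$. It tends
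to zero as $|x|\to\infty$, so $u\geq0$ for $x_{1}\geq0$ by the maximum
principle. Thus $u\geq w$ on the parabolic boundary of
$Q\cap\{t<t_{0}\}$ for every $t_{0}\in(-1,0)$. Both functions are
classical solutions of \eqref{inQ} in $Q$, and hence $u\geq w$ in $Q$.
At $z=0$ this gives
$$
u(t,R\sqrt{-t}\,e_{1})-u(t,0)\geq(-t)^{\delta},\qquad-1<t<0.
$$
So in no neighborhood of the interior point $(0,0)$ is $u$ H\"older
continuous in $x$ with an exponent larger than
$2\delta=S^{2}e^{-S/2}$.

The pair $(Du,j)$ satisfies the hypotheses of Lemma \ref{lem alg} (ii).
Hence $j=c\,aDu$ for a measurable $\bS_{K}$-valued $a$, and $u(t/c,x)$
solves \eqref{par} with the matrix $a(t/c,x)$. This proves that
$\alpha_{P}(2,K)\leq S^{2}e^{-S/2}$.
\end{proof}

\end{document}
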